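\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\kk}{\langle\kappa\rangle}
\newcommand{\ub}{\overline u}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\title[A small solid body migrates across the streamlines]{A small solid body in a channel flow migrates across the streamlines}
\author{Claude}
\date{Autonomous unpublished manuscript}

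\begin{document}

\begin{abstract}
We study a rigid ball of radius $\ep$ moving freely in a viscous fluid which flows through a channel or a pipe, in dimension $d=2$ or $3$. The laminar flow is assumed to be linearly stable. We prove that, on times of order $\ep^{-d}$, the ball crosses the streamlines according to the differential equation predicted by the formal theory of inertial migration. In a plane channel, we show that the walls repel the ball and that it settles near one of finitely many heights. For the Poiseuille flow at small Reynolds number the center of the channel repels it as well, so that it ends up strictly between the center and the wall. This derives the Segr\'e--Silberberg effect from the coupled equations of Navier--Stokes and Newton.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a small rigid ball carried along a channel by a viscous incompressible fluid. We want to know where the ball is, in the cross-section of the channel, after a long time.

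We begin with the equations. Let $d\in\{2,3\}$, $1\leq n<d$, and let $\omega\subset\R^n$ be a bounded Lipschitz domain. The channel is $\Omega=\R^{d-n}\times\omega$; it is a strip, a slab or a pipe. We write $x=(x_\parallel,y)$ with $y\in\omega$, and we split vectors accordingly, $\xi=(\xi_\parallel,\xi_\perp)$. The viscosity and the density of the fluid are equal to 1. In the absence of the ball, the fluid is in the laminar motion
\[
\ub(x)=U(y)e_1,\qquad U\in W^{1,\infty}(\omega),\qquad \Delta U=\text{constant}.
\]
The main examples are the Poiseuille flow $U=R(1-|y|^2)$ in the unit interval $(-1,1)$ or the unit disk, and the Couette flow $U=Ry$ in $(-1,1)$. The parameter $R$ is the Reynolds number.

The ball $B(t)$ has center $h(t)$, radius $\ep$, constant density $\rho_\ep>0$ and mass $m_\ep$. Its angular velocity is a skew-symmetric matrix $\Theta(t)$. With $z=x-h(t)$, the fluid velocity satisfies
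\begin{gather}
\pa_tu+u\cdot\na u-\Delta u+\na p=0,\quad \dive u=0\quad\text{in }\Omega\setminus\overline{B(t)},\label{ns}\\
u=h'+\Theta z\ \text{ on }\pa B(t),\qquad u=\ub\ \text{ on }\pa\Omega,\qquad u-\ub\to0\ \text{ at infinity}.
\end{gather}
Let $D(u)$ be the symmetric part of $\na u$ and $\sigma=2D(u)-pI$. The force per unit area on the ball is $f=\sigma z/\ep$, and Newton's laws read
\begin{equation}\label{newton}
m_\ep h''=\int_{\pa B(t)}f,\qquad \frac{2m_\ep\ep^2}{d+2}\,\Theta'=\int_{\pa B(t)}(f\otimes z-z\otimes f).
\end{equation}

We work with weak solutions. We extend $u$ by $h'+\Theta z$ inside the ball, we let $\rho$ be equal to $\rho_\ep$ in the ball and to 1 outside, and we set
\[
v=u-\ub,\qquad D_t=\pa_t+u\cdot\na,\qquad \EE_0=\int_\Omega\rho|v|^2\Big|_{t=0}.
\]
Let $V$ be the space of divergence free fields of $H^1_0(\Omega)$; the smooth compactly supported ones are dense in $V$. A \emph{test field} on $[s,t]$ is an element $\ph$ of $L^\infty(s,t;V)\cap H^1(s,t;L^2)$, and for such a field we define
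\[
\WW_s^t(\ph)=\Bigl[\int_\Omega\rho v\cdot\ph\Bigr]_s^t+\int_s^t\!\!\int_\Omega\bigl(-\rho v\cdot D_t\ph+\rho(v\cdot\na\ub)\cdot\ph+\na v:\na\ph\bigr).
\]
We say that $(u,h)$ is a \emph{weak solution} of \eqref{ns}--\eqref{newton} on $[0,T)$, $T\leq\infty$, if:
\begin{itemize}
\item $h\in W^{1,\infty}_{\rm loc}([0,T))$, $\overline{B(t)}\subset\Omega$, $v\in C_w([0,T);L^2)\cap L^2_{\rm loc}([0,T);V)$, and $u=h'+\Theta z$ in $B(t)$ for almost every $t$;
\item $\WW_s^t(\ph)=0$ for every test field such that $D(\ph)=0$ in the ball;
\item for $s=0$ and for almost every $s>0$, for every $t\in(s,T)$, and for every test field $a$ such that $D(\ub+a)=0$ in the ball,
\begin{equation}\label{energy}
\Bigl[\frac12\int_\Omega\rho|v|^2\Bigr]_s^t+\int_s^t\!\!\int_\Omega\bigl(|\na v|^2+\rho(v\cdot\na\ub)\cdot v\bigr)\leq\WW_s^t(a).
\end{equation}
\end{itemize}
The right-hand side of \eqref{energy} does not depend on the choice of $a$. This is the strong energy inequality; strong solutions satisfy it with equality, as one sees by testing with $v-a$. For the construction of weak solutions up to a contact with the wall we refer to \cite{CST,GLS}, where the fluid is at rest on the boundary. We do not adapt these constructions here. Our results are a priori statements, valid for every weak solution, and they exclude contact on the time intervals that they cover.

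The limit $\ep\to0$ has been much studied on bounded time intervals. Lacave and Takahashi \cite{LT} proved that a small disk does not affect a planar fluid when the data are small. He and Iftimie \cite{HI2,HI3} obtained this conclusion for large data and arbitrary shapes, in dimensions two and three, when the density of the body tends to infinity. Feireisl, Roy and Zarnescu \cite{FRZ} treated bounded densities and many bodies. The motion of the body is harder to describe, and it is left undetermined in \cite{LT,HI2}. Bravin and Ne\v casov\'a \cite{BN} showed that a very heavy body keeps its initial velocity, and Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} recently gave conditions under which small balls follow the flow.

A ball which follows the flow $\ub$ keeps the same lateral position $h_\perp$ forever. Experiments show something else. Segr\'e and Silberberg \cite{SS} discovered in 1961 that small spheres in a Poiseuille flow leave both the wall and the axis of the pipe, and gather at about $0.6$ radii from the axis. This effect is now used to sort particles and cells \cite{DC}. It is absent from the Stokes equations, by reversibility \cite{Br}. It was explained through formal expansions of a steady problem by Cox and Brenner \cite{CB}, Ho and Leal \cite{HL} and Vasseur and Cox \cite{VC} for small $R$, and by Schonberg and Hinch \cite{SH} and Asmolov \cite{As} for finite $R$; see \cite{MMG,HLR} for pipes and ducts. There are rigorous results on the equilibria of a body of fixed size in a channel, for example \cite{BGG}. We know of no earlier proof that solutions of \eqref{ns}--\eqref{newton} obey the predicted law, or that they migrate at all.

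To state our results we need one hypothesis and one definition. Let $H$ be the closure of $V$ in $L^2$, $\mathbf P$ the orthogonal projection on $H$, $\mathbf A$ the Stokes operator, and $\mathbf L\ph=\mathbf A\ph+\mathbf P(\ub\cdot\na\ph+\ph\cdot\na\ub)$. We assume that the laminar flow is linearly stable: for some $C,\lambda>0$,
\begin{equation}\tag{S}\label{S}
\norm{e^{-t\mathbf L}}_{H\to H}\leq Ce^{-2\lambda t}\qquad\text{for all }t\geq0.
\end{equation}
By the Poincar\'e inequality this holds when $\na U$ is small. It holds for the plane Couette flow at every Reynolds number \cite{Ro}. According to numerical computations \cite{Or}, it holds for the plane Poiseuille flow when $R<5772$.

Given $h\in\Omega$, let $E=D(\ub)(h)$ and let $\varpi_d$ be the volume of the unit ball. Seen from far away, the ball acts on the fluid as a force dipole. The response of the channel is the solution $Z$, vanishing on $\pa\Omega$, of
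\begin{equation}\label{outer}
\begin{gathered}
-\Delta Z+(U-U(h_\perp))\pa_1Z+Z\cdot\na\ub+\na q=(d+2)\varpi_d\dive(E\delta_h),\\
\dive Z=0.
\end{gathered}
\end{equation}
This field, constructed in Lemma \ref{reg}, is singular at $h$, but its even part is continuous there. We define the \emph{drift} $M:\omega\to\R^n$ by
\begin{equation}\label{defM}
M(h_\perp)=\lim_{z\to0}\tfrac12\bigl(Z(h+z)+Z(h-z)\bigr)_\perp .
\end{equation}
Problem \eqref{outer} is the outer problem of \cite{SH}, and it does not involve $\ep$. Finally, we set
\[
\beta=|\ln\ep|^{1/2}\ \text{ if }d=2,\qquad \beta=\ep^{-1/2}\ \text{ if }d=3.
\]
Our first result is the migration law.

\begin{teo}\label{law}
Assume \eqref{S}. Then $M$ is real analytic in $\omega$. For every compact set $K\subset\omega$ there exist $\ep_0,C>0$ with the following property. If
\[
\ep\leq\ep_0,\qquad 0<\rho_\ep\leq\ep^{-1/2},\qquad \EE_0\leq\ep_0,
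\]
then every weak solution satisfies
\begin{equation}\label{main}
\int_s^t\bigl|h_\perp'-\ep^dM(h_\perp)\bigr|\leq C\bigl(\beta\sqrt{\EE_0}+\ep\bigr)e^{-\lambda s}+C\ep^{d+\frac12}(1+t-s)
\end{equation}
for all $0\leq s\leq t<T$ such that $h_\perp([0,t])\subset K$.

In particular, let $Y:[0,\tau_1]\to\omega$ be a solution of $Y'=M(Y)$. If $h_\perp(0)=Y(0)$ and $\ep+\beta^2\EE_0$ is small enough, then
\begin{equation}\label{ode}
|h_\perp(t)-Y(\ep^dt)|\leq C'\bigl(\beta\sqrt{\EE_0}+\sqrt\ep\bigr)\qquad\text{for }0\leq t<\min(T,\tau_1\ep^{-d}),
\end{equation}
where $C'$ depends only on $\Omega$, $U$ and $Y$.
\end{teo}

The density of the ball may tend to zero or to infinity, and it does not appear in the limit. The initial velocity of the ball need not be adapted to the flow: a bounded perturbation supported within distance $2\ep$ of $h(0)$ has $\EE_0\leq C\ep^{d-1/2}$, so that $\beta^2\EE_0\to0$.

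The constants in \eqref{main} are independent of time. In a plane channel we can therefore follow the ball up to $t=\infty$, for fixed $\ep$.

\begin{teo}\label{focus}
Let $\omega=(-1,1)$ and $d\in\{2,3\}$. Assume \eqref{S} and $U'(\pm1)\neq0$.
\begin{enumerate}
\item The walls are repelling: with $\alpha_2=\frac7{24}$ and $\alpha_3=\frac{55}{576}$,
\begin{equation}\label{wall}
M(\mp(1-b))=\pm b^{3-d}\bigl(\alpha_d\,U'(\mp1)^2+o(1)\bigr)\qquad\text{as }b\to0^+.
\end{equation}
The set $\mathcal Z$ of zeros of $M$ is finite and non-empty.
\item For every $\eta>0$ there exist $\ep_1,\tau_*>0$ such that the following holds for every weak solution with
\begin{equation}\label{data}
\ep+\beta^2\EE_0\leq\ep_1,\qquad \rho_\ep\leq\ep^{-1/2},\qquad |h_\perp(0)|\leq1-\eta.
\end{equation}
The function $h_\perp$ stays in a compact subset of $(-1,1)$ which depends only on $U$ and $\eta$. The set of times where $\dist(h_\perp(t),\mathcal Z)\geq\eta$ has measure at most $\tau_*\ep^{-d}$. If $T=\infty$, there is $y_*\in\mathcal Z$ such that $|h_\perp(t)-y_*|<\eta$ for all large $t$.
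\end{enumerate}
\end{teo}

The constant $55/576$ agrees with the one found formally by Cox and Hsu \cite{CH}. For the Poiseuille flow the center of the channel belongs to $\mathcal Z$, by symmetry. The Segr\'e--Silberberg effect is the fact that the ball does not go there.

\begin{teo}\label{pinch}
Let $\omega=(-1,1)$, $d\in\{2,3\}$ and $U=R(1-y^2)$. There exists $R_*>0$ such that the following holds for $0<R<R_*$.
\begin{enumerate}
\item Hypothesis \eqref{S} is satisfied, $M$ is odd and $M'(0)>0$. Hence $M$ has a smallest zero $y_-$ and a largest zero $y_+$ in $(0,1)$.
\item For every $\eta>0$ there exist $\ep_1,\tau_*>0$ such that, if \eqref{data} holds and $|h_\perp(0)|\geq\eta$, then $h_\perp$ never changes sign and
\[
y_--\eta\leq|h_\perp(t)|\leq y_++\eta\qquad\text{for }\tau_*\ep^{-d}\leq t<T .
\]
\end{enumerate}
\end{teo}

Numerical evaluations for $d=3$ \cite{HL,VC,SH} indicate that $y_-=y_+\approx0.6$. We do not prove that $y_-=y_+$. In a pipe we prove the migration law, but we do not determine the sign of $M$.

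Let us explain the proof. The disturbance created by the ball vanishes as $\ep\to0$, and compactness arguments such as that of \cite{HI2} keep no trace of it. Here this disturbance is what moves the ball, and we need the lateral velocity with an error $o(\ep^d)$ over times $\ep^{-d}$. We compare the solution with a steady flow centered at the true position of the ball, so that no error on the position accumulates. There are two difficulties. First, an energy estimate controls the velocity of the ball only up to the factor $\beta$, and this is too crude to identify the drift of the steady flow. We use instead a reciprocal identity, as in the formal works \cite{CB,HL}, together with cancellations due to parity. Second, \eqref{S} does not make the energy decrease, and it concerns the channel without the ball. We transfer it to the coupled system by a duality argument, of the type used by Schatz \cite{Sc} for indefinite elliptic problems. The sign of $M$ is then obtained from explicit integrals.

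The paper is organized as follows. Section \ref{prel} contains the linear estimates and the cut-offs. The steady flow is constructed in Section \ref{steady} and Theorem \ref{law} is proved in Section \ref{temp}. We study $M$ in Section \ref{drift}, and we complete the proofs of Theorems \ref{focus} and \ref{pinch} in Section \ref{limit}.

\section{Notation and preliminary results}\label{prel}

We assume \eqref{S} throughout. Unless otherwise stated, integrals are over $\Omega$ and $\norm\cdot$ is the $L^2$ norm. We equip $V$ with the norm $\norm{\na\ph}$, which controls the $L^p$ norms for $2\leq p\leq6$.

Until the end of Section \ref{temp} we fix $K$, we set $r=\frac16\min(1,\dist(K,\pa\omega))$, and we consider centers $h$ with $h_\perp\in K$. The constants $C$ depend only on $\Omega$, $U$ and $K$, and $\ep$ is small in terms of these. We write $B_s=B(h,s)$ and $B=B_\ep$, and we denote by $(\ph)_{\pa B}$ the mean value of $\ph$ on $\pa B$. The words even and odd refer to the symmetry $z\mapsto-z$, where $z=x-h$. We set
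\[
V_h=\{\ph\in V;\ D(\ph)=0\text{ in }B\}.
\]
We will often use the inequalities
\begin{equation}\label{small}
\beta^2\leq\ep^{-1},\qquad \beta^2\ep^d\leq\ep^{3/2},\qquad \norm\ph_{L^2(B_{2\ep})}\leq C\ep^{d/3}\norm\ph_{L^6(B_{2\ep})},
\end{equation}
and the interior estimate for the Stokes system \cite[Chapter IV]{Ga}: if $\ph\in H^1(B_{2r})$ is divergence free and $-\Delta\ph+\na q=f$ in $B_{2r}$, then
\begin{equation}\label{interior}
\norm{\na\ph}_{L^6(B_r)}+\norm\ph_{C^{1/2}(B_r)}\leq C\norm\ph_{H^2(B_r)}\leq C\bigl(\norm f_{L^2(B_{2r})}+\norm\ph_{H^1(B_{2r})}\bigr).
\end{equation}

The linearized operator in the frame moving with velocity $\ub(h)$ is described by
\[
\CC_h\ph=(U-U(h_\perp))\pa_1\ph+\ph\cdot\na\ub,\qquad \BB_h(\ph,\psi)=\int\na\ph:\na\psi+\int\CC_h\ph\cdot\psi.
\]
The transport term is skew-symmetric, so that
\begin{equation}\label{garding}
\BB_h(\ph,\ph)\geq\norm{\na\ph}^2-C_0\norm\ph^2,\qquad C_0=\norm{\na U}_{L^\infty}.
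\end{equation}

\begin{lem}\label{lin}
\begin{enumerate}
\item The form $\BB_h$ defines an isomorphism from $V$ to $V'$. Its inverse is bounded uniformly for $h\in\Omega$.
\item If $g\in L^2(0,t_1;H)$, the solution of $-\pa_t\ph+\mathbf L^*\ph=e^{\lambda t}g$, $\ph(t_1)=0$, satisfies
\[
\sup_{[0,t_1]}e^{-2\lambda t}\norm{\na\ph}^2+\int_0^{t_1}e^{-2\lambda t}\bigl(\norm{\pa_t\ph}^2+\norm{\mathbf A\ph}^2\bigr)\leq C\int_0^{t_1}\norm g^2,
\]
with $C$ independent of $t_1$.
\end{enumerate}
\end{lem}
\begin{proof}
The operator associated with $\BB_h$ is $\mathbf L-U(h_\perp)\pa_1$. Its semigroup is $e^{-t\mathbf L}$ composed with a translation in $x_1$, so by \eqref{S} this operator has a uniformly bounded inverse on $H$. Given $f\in V'$, we solve the coercive problem $\BB_h(\ph_1,\cdot)+C_0\ph_1=f$, and then $\BB_h(\ph_2,\cdot)=C_0\ph_1$. The sum $\ph_1+\ph_2$ is the required solution, and \eqref{garding} bounds it in $V$.

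For the second assertion, $\psi=e^{-\lambda t}\ph$ solves $-\pa_t\psi+(\mathbf L^*-\lambda)\psi=g$. Duhamel's formula, \eqref{S} and Young's inequality bound $\psi$ in $L^2(0,t_1;H)$. The energy estimate then bounds it in $L^2(0,t_1;V)$. Hence $-\pa_t\psi+\mathbf A\psi$ is bounded in $L^2(0,t_1;H)$, and we conclude by multiplying it by $\mathbf A\psi$.
\end{proof}

We next define divergence free cut-offs. Let $\chi_s=\chi(z/s)$, where $\chi$ is smooth, equal to 1 near the closed unit ball and supported in $\{|z|<2\}$. Let $\mathfrak B_s$ be the Bogovskii operator on the annulus $B_{2s}\setminus\overline{B_s}$, obtained by scaling from $s=1$. It is a right inverse of the divergence, from mean-free $L^2$ functions to $H^1_0$, and $\norm{\na\mathfrak B_sg}\leq C\norm g$ \cite[Section III.3]{Ga}. If $\ph$ is divergence free in $B_{2s}$, the field
\[
\TT_s\ph=\chi_s\ph-\mathfrak B_s(\na\chi_s\cdot\ph)
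\]
is divergence free, equal to $\ph$ in $B_s$, and zero outside $B_{2s}$. We use it at two scales:
\[
\TT\ph=\TT_{2r}\ph,\qquad \RR\ph=\TT_\ep(\ph-\overline\ph),
\]
where $\overline\ph$ is the mean value of $\ph$ on $B_{2\ep}$. Thus $\ph-\RR\ph=\overline\ph$ in $B$; this is essentially the restriction operator of \cite{FRZ}. By scaling and the Poincar\'e inequality,
\begin{equation}\label{restr}
\norm{\RR\ph}\leq C\norm\ph_{L^2(B_{2\ep})},\qquad\norm{\na\RR\ph}\leq C\norm{\na\ph}_{L^2(B_{2\ep})}.
\end{equation}
Together with \eqref{small} and \eqref{interior}, this gives
\begin{equation}\label{restr2}
\norm{\na\RR\ph}\leq C\ep^{2/3}\norm{\mathbf A\ph}\qquad\text{for $\ph$ in the domain of }\mathbf A.
\end{equation}

\begin{lem}\label{infsup}
The form $\BB_h$ defines an isomorphism from $V_h$ to $V_h'$, and the norm of its inverse is at most $C$.
\end{lem}
\begin{proof}
Let $a\in V_h$ satisfy $\BB_h(a,\cdot)=f$ on $V_h$. By Lemma \ref{lin} there is $\ph\in V$ such that $\BB_h(\psi,\ph)=\int\psi\cdot a$ for all $\psi\in V$, and $\norm{\na\ph}+\norm{\mathbf A\ph}\leq C\norm a$. Since $\ph-\RR\ph\in V_h$,
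\[
\norm a^2=\langle f,\ph-\RR\ph\rangle+\BB_h(a,\RR\ph)\leq C\bigl(\norm f_{V_h'}+\ep^{2/3}\norm{\na a}\bigr)\norm a .
\]
With \eqref{garding} we get $\norm{\na a}\leq C\norm f_{V'_h}$ for small $\ep$. The same argument applies to the transposed form, and this gives surjectivity.
\end{proof}

We need two classical Stokes flows in $\R^d$. The first is the disturbance of the strain $Ez$ by a rigid ball. It is given by $A_\ep=-Ez$ in $B$ and
\[
A_\ep=-\frac{\ep^{d+2}}{|z|^{d+2}}Ez-\frac{d+2}2\,(z\cdot Ez)\,z\Bigl(\frac{\ep^d}{|z|^{d+2}}-\frac{\ep^{d+2}}{|z|^{d+4}}\Bigr)\quad\text{outside }B,
\]
with exterior pressure $-(d+2)\ep^d(z\cdot Ez)|z|^{-d-2}$. The flow $Ez+A_\ep$ vanishes on $\pa B$, where its traction is $(d+2)Ez/\ep$. Therefore
\begin{equation}\label{strain}
\int_{\R^d}\na A_\ep:\na\ph=-(d+2)\int_BE:D(\ph)
\end{equation}
for all compactly supported divergence free $\ph\in H^1$. As $\ep\to0$, the field $\ep^{-d}A_\ep$ tends in $L^1_{\rm loc}$ to
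\[
Z^0=-\frac{d+2}2\,\frac{(z\cdot Ez)\,z}{|z|^{d+2}},
\]
which solves the Stokes system with the right-hand side of \eqref{outer}. Both $A_\ep$ and $Z^0$ are odd.

For the second flow, let $G$ be the fundamental solution of the Stokes system with force $e\delta_h$, where $|e|=1$. Let $G_\ep$ be its convolution with the normalized surface measure of $\{|z|=\ep\}$. It is even and continuous. It is constant in $B$, because it is made of second derivatives of a function which is radial and biharmonic there. Outside $B$, the mean value formula for biharmonic functions gives $G_\ep=G+\frac{\ep^2}{2d}\Delta G$. Hence $\norm{\na G_\ep}_{L^2(B_{4r})}\leq C\beta$. Since $(\ph)_{\pa B}\cdot e=\int\na G_\ep:\na\TT\ph$, we obtain
\begin{equation}\label{cap}
|(\ph)_{\pa B}|\leq C\beta\norm{\na\ph}\qquad\text{for all }\ph\in V.
\end{equation}

The next lemma corrects these flows to account for the walls and for the laminar flow. For a field $X$ we set
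\[
N_X=|X|+|z||\na X|,\qquad [X]=\norm{N_X}_{L^{6/5}(B_{4r})}+\norm{|z|N_X}_{L^2(B_{4r})}.
\]

\begin{lem}\label{reg}
Let $X$ be a linear combination of $A_\ep$, $Z^0$ and $G_\ep$, and let $f$ be the corresponding force. There is a unique $X^\sharp\in V$ such that $\TT X+X^\sharp$ solves $-\Delta Z+\CC_hZ+\na q=f$ in $\Omega$. Moreover:
\begin{enumerate}
\item $\norm{\na X^\sharp}\leq C[X]$;
\item $\norm{\na X^\sharp}_{L^6(B_r)}\leq C\norm{N_X}_{L^2(B_{4r})}$;
\item if $X$ is odd, the even part of $X^\sharp$ has norm at most $C[X]$ in $H^2(B_r)$.
\end{enumerate}
The same is true if $\CC_h$ is replaced by its transpose or by zero.
\end{lem}
\begin{proof}
For smooth $\ph\in V$ we have $\langle f,\ph\rangle=\langle-\Delta X,\TT\ph\rangle$. The equation for $X^\sharp$ is therefore
\begin{equation}\label{sharp}
\BB_h(X^\sharp,\ph)=\int_{B_{4r}\setminus B_{2r}}\bigl(\na X:\na\TT\ph-\na\TT X:\na\ph\bigr)-\int\CC_h\TT X\cdot\ph .
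\end{equation}
The quantity $[X]$ controls the $H^1$ norm of $X$ on the annulus, and $|\CC_hX|\leq CN_X$. So the right-hand side is at most $C[X]\norm{\na\ph}$, and Lemma \ref{lin} gives existence, uniqueness and (1).

In $B_{2r}$ we have $-\Delta X^\sharp+\na q=-\CC_hX-\CC_hX^\sharp$, so (2) follows from \eqref{interior}. Let $\CC_h^0$ be the operator $\CC_h$ with $U$ replaced by its first order Taylor polynomial at $h_\perp$. It preserves parity, and $|(\CC_h-\CC_h^0)X|\leq C|z|N_X$. If $X$ is odd, the even part of $X^\sharp$ thus solves the Stokes system in $B_{2r}$ with force the even part of
\begin{equation}\label{evenforce}
-(\CC_h-\CC_h^0)X-\CC_hX^\sharp.
\end{equation}
This has $L^2$ norm at most $C[X]$, and \eqref{interior} gives (3). The other two cases are identical.
\end{proof}

The solution of \eqref{outer} is by definition $Z=\TT Z^0+(Z^0)^\sharp$. By Lemma \ref{lin} it does not depend on the cut-off. Assertion (3) shows that the limit \eqref{defM} exists.

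Finally we describe how to move the center. Let $\chi_0$ be smooth, equal to 1 on $B_{4r}$ and supported in $B_{5r}$. For a small lateral vector $\xi$, we set $\Psi(x)=x+\chi_0(x)\xi$ and we define the Piola transform
\[
(\Pi_\xi\ph)\circ\Psi=(\det\na\Psi)^{-1}(\na\Psi)\ph .
\]
It is an automorphism of $V$, it acts on $B_{4r}$ as the translation by $\xi$, and it maps $V_h$ onto $V_{h+\xi}$. Differentiating in $\xi$, we find
\begin{equation}\label{piola}
\norm{\Pi_\xi\ph-\ph}\leq C|\xi|\norm{\na\ph}.
\end{equation}
The function $U$ is analytic in $\omega$. After the change of variables $\Psi$, we see that
\begin{equation}\label{forms}
\BB_{h+\xi}(\Pi_\xi\ph,\Pi_\xi\psi)\qquad\text{and}\qquad\int(\Pi_\xi\ph_1\cdot\na\Pi_\xi\ph_2)\cdot\Pi_\xi\psi
\end{equation}
are bounded multilinear forms on $V$ which depend analytically on $\xi$. They do not involve $\ep$.

\begin{lem}\label{analytic}
The drift $M$ is real analytic in $\omega$.
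\end{lem}
\begin{proof}
We write \eqref{sharp} for $X=Z^0$ at the center $h+\xi$ and we pull it back by $\Pi_\xi$. The form and the right-hand side are analytic in $\xi$. So $\Pi_\xi^{-1}(Z^0)^\sharp$ is analytic with values in $V$. By Taylor's formula for $U$, the force \eqref{evenforce}, translated back by $\xi$, is analytic with values in $L^2(B_{2r})$. By \eqref{interior}, the value at $h$ of the even part of $\Pi_\xi^{-1}(Z^0)^\sharp$ is a bounded linear function of these two objects. Its lateral component is $M(h_\perp+\xi)$.
\end{proof}

\section{Steady flow near the rigid body}\label{steady}

We now construct the flow with which the solution will be compared.

\begin{prop}\label{prop}
For $h_\perp\in K$ there exist $a_h\in V$, a vector $c_h$ and a skew-symmetric matrix $\Theta_h$ such that $\ub+a_h=c_h+\Theta_hz$ in $B$ and
\begin{equation}\label{steadyeq}
\BB_h(a_h,\ph)+\int(a_h\cdot\na a_h)\cdot\ph=0\qquad\text{for all }\ph\in V_h.
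\end{equation}
They have the following properties.
\begin{enumerate}
\item $\norm{\na a_h}\leq C\ep^{d/2}$, $\norm{a_h}\leq C\beta\ep^d$, $|c_h-\ub(h)|\leq C\ep^{3/2}$ and $|\Theta_h|\leq C$.
\item A translation of $h_\parallel$ translates $a_h$ and does not change $c_h$ and $\Theta_h$. For a small lateral vector $\xi$ with $h_\perp+\xi\in K$,
\[
\norm{a_{h+\xi}-a_h}\leq C\ep^{d/2}|\xi|,\qquad|c_{h+\xi}-c_h|+|\Theta_{h+\xi}-\Theta_h|\leq C|\xi|.
\]
\item $|(c_h)_\perp-\ep^dM(h_\perp)|\leq C\ep^{d+1/2}$.
\end{enumerate}
\end{prop}
\begin{proof}
The constraint in $B$ means that $a_h+\RR\ub\in V_h$, and $\norm{\na\RR\ub}\leq C\ep^{d/2}$. The trilinear term is bounded on $V$. Lemma \ref{infsup} and the contraction principle give a solution with $\norm{\na a_h}\leq C\ep^{d/2}$, which is unique in a fixed neighborhood of $0$ in $V$. Note that $c_h=(\ub+a_h)_{\pa B}$ and that $\Theta_h$ is the mean value of $\na(\ub+a_h)$ on $B$. In particular $|\Theta_h|\leq C$.

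\emph{Proof of (1).} We write $a_h=\TT A_\ep+a^1$ and we claim that
\begin{equation}\label{a1}
\norm{\na a^1}\leq C\ep^{1+d/2}.
\end{equation}
Let $\ub_1$ be the first order Taylor polynomial of $\ub$ at $h$. Since $\ub_1+A_\ep$ is rigid in $B$, we have $a^1+\RR(\ub-\ub_1)\in V_h$, and $\norm{\na\RR(\ub-\ub_1)}\leq C\ep^{1+d/2}$. Next, $N_{A_\ep}\leq C\ep^d|z|^{1-d}$, so that $[A_\ep]\leq C\ep^d$. By \eqref{strain} and Lemma \ref{reg},
\begin{equation}\label{BA}
\BB_h(\TT A_\ep,\ph)=-(d+2)\int_BE:D(\ph)+O(\ep^d)\norm{\na\ph}\qquad\text{for }\ph\in V.
\end{equation}
The nonlinear term in \eqref{steadyeq} is also $O(\ep^d)\norm{\na\ph}$. Hence $|\BB_h(a^1,\ph)|\leq C\ep^d\norm{\na\ph}$ on $V_h$, and Lemma \ref{infsup} yields \eqref{a1}.

The formula for $A_\ep$ gives
\begin{equation}\label{Lp}
\norm{\TT A_\ep}\leq C\beta\ep^d,\qquad\norm{\TT A_\ep}_{L^p}\leq C\ep^{1+d/p}\quad\text{for }p=3,4.
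\end{equation}
The bound on $\norm{a_h}$ follows. Since $A_\ep$ is odd, \eqref{cap} gives $|c_h-\ub(h)|\leq C\ep^2+C\beta\ep^{1+d/2}\leq C\ep^{3/2}$.

\emph{Proof of (2).} The first statement follows from uniqueness. Let $\tilde a=\Pi_\xi^{-1}a_{h+\xi}$. The forms \eqref{forms} differ by $O(|\xi|)$ from their values at $\xi=0$. So $\tilde a$ satisfies \eqref{steadyeq} up to an error $C|\xi|\ep^{d/2}\norm{\na\ph}$. Moreover
\[
\tilde a-a_h+\RR\bigl(\ub(\cdot+\xi)-\ub\bigr)\in V_h,
\]
and the last term has norm at most $C|\xi|\ep^{d/2}$ in $V$. Subtracting the two equations and using Lemma \ref{infsup}, we get
\[
\norm{\na(\tilde a-a_h)}\leq C|\xi|\ep^{d/2}+C\ep^{d/2}\norm{\na(\tilde a-a_h)},
\]
and the last term is absorbed. We conclude with \eqref{piola}, \eqref{cap} and the expressions of $c_h$ and $\Theta_h$ as mean values.

\emph{Proof of (3).} Let $e$ be a lateral unit vector, and let $\Phi\in V$ be the solution of
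\[
\BB_h(\psi,\Phi)=(\psi)_{\pa B}\cdot e\qquad\text{for all }\psi\in V.
\]
The function $N_{G_\ep}$ is bounded in $L^2(B_{4r})$. By Lemma \ref{reg} for the transposed operator,
\[
\Phi=\TT G_\ep+G_\ep^\sharp,\qquad\norm{\na G_\ep^\sharp}+\norm{\na G_\ep^\sharp}_{L^6(B_r)}\leq C.
\]
Let $\zeta=\RR G_\ep^\sharp$. Then $\norm{\na\zeta}\leq C\ep^{d/3}$, and $\Phi-\zeta$ is constant in $B$. We use $\Phi-\zeta$ in \eqref{steadyeq}. Since $\ub\cdot e=0$, we obtain
\begin{equation}\label{recip}
c_h\cdot e=\BB_h(a_h,\Phi)=\BB_h(a_h,\zeta)+\int a_h\otimes a_h:\na(\Phi-\zeta).
\end{equation}

In the last integral, the contribution of $G_\ep^\sharp-\zeta$ is at most $C\norm{a_h}_{L^4}^2\leq C\ep^{2+d/2}$. For the contribution of $\TT G_\ep$ we use parity: $A_\ep\otimes A_\ep:\na G_\ep$ is odd, so its integral over $B_{2r}$ vanishes. Therefore
\begin{align*}
\Bigl|\int a_h\otimes a_h:\na\TT G_\ep\Bigr|&\leq C\ep^{2d}+C\beta\bigl(\norm{\TT A_\ep}_{L^3}+\norm{a^1}_{L^3}\bigr)\norm{a^1}_{L^6}\\
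&\leq C\ep^{2d}+C\beta\ep^{2+5d/6}.
\end{align*}
For the other term of \eqref{recip}, we use \eqref{a1}, \eqref{BA} and the equality $D(\zeta)=D(\Phi)$ in $B$:
\[
\BB_h(a_h,\zeta)=-(d+2)\int_BE:D(\Phi)+O(\ep^{1+5d/6}).
\]
For $d=2$ and $d=3$ all these errors are $O(\ep^{d+1/2})$. By \eqref{strain} and the definition of $A_\ep^\sharp$,
\[
-(d+2)\int_BE:D(\Phi)=\BB_h(\TT A_\ep+A_\ep^\sharp,\Phi)=(A_\ep^\sharp)_{\pa B}\cdot e .
\]
It remains to compare $\ep^{-d}A_\ep$ with $Z^0$. Their difference $X$ is odd and $N_X\leq C|z|^{1-d}\min(1,\ep^2|z|^{-2})$. Hence
\[
[X]\leq C\bigl(\ep^{1-d/6}+\ep^{2-d/2}\bigr)\leq C\ep^{1/2}.
\]
A mean value on $\pa B$ depends only on the even part. Lemma \ref{reg} (3) and the embedding $H^2\subset C^{1/2}$ give
\[
\ep^{-d}(A_\ep^\sharp)_{\pa B}\cdot e=((Z^0)^\sharp)_{\pa B}\cdot e+O(\ep^{1/2})=M(h_\perp)\cdot e+O(\ep^{1/2}).
\]
This proves the proposition.
\end{proof}

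\section{Temporal estimate and migration law}\label{temp}

In this section we prove Theorem \ref{law}. We consider a weak solution on an interval $[0,t_0]$ where $h_\perp\in K$, and we set
\[
a(t)=a_{h(t)},\qquad w=v-a,\qquad\mu=\ep^{d+1/2}/\beta .
\]
For almost every $t$ we have $w\in V_{h(t)}$. More precisely $w=\ell+Wz$ in $B$, with $\ell=h'-c_h$ and $W=\Theta-\Theta_h$. By \eqref{cap} and Proposition \ref{prop},
\begin{equation}\label{vel}
\begin{gathered}
|\ell|\leq C\beta\norm{\na w},\qquad|W|\leq C\ep^{-d/2}\norm{\na w},\\
|h'-\ub(h)|\leq C(\ep^{3/2}+\beta\norm{\na w}),\qquad|h_\perp'|\leq C(\ep^d+\beta\norm{\na w}).
\end{gathered}
\end{equation}
Part (2) of the proposition shows that $a$ is a test field and that
\begin{equation}\label{dta}
\norm{\pa_ta+h_\parallel'\cdot\na_\parallel a}\leq C\ep^{d/2}|h_\perp'|.
\end{equation}
Our goal is to show that $\norm{\na w}$ is of order $\mu$ on average. We first write the equation for $w$.

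\begin{lem}\label{eqw}
There are linear forms $F(t)$ on $V_{h(t)}$ satisfying
\begin{equation}\label{F}
|\langle F,\ph\rangle|\leq C\bigl(\ep^{1/2}\norm{\na w}+\mu\bigr)\norm{\na\ph}
\end{equation}
such that, for every test field with $D(\ph)=0$ in the ball,
\begin{equation}\label{weakw}
\Bigl[\int\rho w\cdot\ph\Bigr]_s^t+\int_s^t\Bigl(\int\bigl(-\rho w\cdot D_t\ph+(w\cdot\na\ub)\cdot\ph+\na w:\na\ph\bigr)+\langle F,\ph\rangle\Bigr)=0.
\end{equation}
For the same times $s,t$ as in \eqref{energy} we also have
\begin{equation}\label{relen}
\Bigl[\frac12\int\rho|w|^2\Bigr]_s^t+\int_s^t\Bigl(\norm{\na w}^2+\int(w\cdot\na\ub)\cdot w+\langle F,w\rangle\Bigr)\leq0 .
\end{equation}
\end{lem}
\begin{proof}
We define
\[
\langle F,\ph\rangle=\int\rho\,D_t(\ub+a)\cdot\ph+\int\na a:\na\ph-\int(w\cdot\na\ub)\cdot\ph,
\]
and we note that $D_t\ub=v\cdot\na\ub$. Since $u$ is divergence free and transports the ball,
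\[
\Bigl[\int\rho a\cdot\ph\Bigr]_s^t=\int_s^t\!\!\int\rho\,(D_ta\cdot\ph+a\cdot D_t\ph)
\]
for every test field $\ph$. Subtracting this from $\WW_s^t(\ph)=0$ gives \eqref{weakw}. Taking $\ph=a$ and adding half of the identity to \eqref{energy} gives \eqref{relen}.

Now let $\ph\in V_h$. By \eqref{steadyeq},
\[
\langle F,\ph\rangle=\int\bigl(\pa_ta+\ub(h)\cdot\na a+w\cdot\na a\bigr)\cdot\ph+(\rho_\ep-1)\int_BD_t(\ub+a)\cdot\ph .
\]
By \eqref{dta} and an integration by parts in $x_\parallel$, the first integral is at most
\[
C\bigl(|h'-\ub(h)|\,\beta\ep^d+\ep^{d/2}|h'_\perp|+\ep^{d/2}\norm{\na w}\bigr)\norm{\na\ph}.
\]
In the ball we have
\[
D_t(\ub+a)=\frac{dc_h}{dt}+\frac{d\Theta_h}{dt}z+\Theta_h^2z+\Theta_hWz,
\]
and the two time derivatives are bounded by $C|h_\perp'|$. There we also have $\ph=\ell_\ph+W_\ph z$, where $\ell_\ph$ and $W_\ph$ are bounded as in the first line of \eqref{vel}. The matrix $\Theta_h^2$ is symmetric, so $\Theta_h^2z$ is orthogonal to $\ph$ in $L^2(B)$. Since $|\rho_\ep-1||B|\leq C\ep^{d-1/2}$, the second term is at most
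\[
C\ep^{d-1/2}\bigl(\beta|h'_\perp|+\ep^{2-d}\norm{\na w}\bigr)\norm{\na\ph}.
\]
We obtain \eqref{F} from these two bounds, \eqref{vel} and \eqref{small}.
\end{proof}

Let $E_0=\int\rho|w|^2$ at $t=0$. By Proposition \ref{prop} we have $|a|\leq C\ep$ in $B$, and so
\begin{equation}\label{E0}
E_0\leq2\EE_0+C\ep^{d+3/2}.
\end{equation}

\begin{lem}\label{decay}
If $E_0$ and $\ep$ are small enough, then for all $t_1\leq t_0$
\[
\Gamma(t_1):=\Bigl(\int_0^{t_1}e^{2\lambda t}\norm{\na w}^2dt\Bigr)^{1/2}\leq C\bigl(\sqrt{E_0}+\mu e^{\lambda t_1}\bigr).
\]
\end{lem}
\begin{proof}
Let $\Lambda^2=\int_0^{t_1}e^{2\lambda t}\norm w^2dt$. By \eqref{small},
\begin{equation}\label{rhonorm}
\int\rho|\psi|^2\leq\norm\psi^2+C\ep^{5/6}\norm{\na\psi}^2\qquad\text{for }\psi\in V.
\end{equation}
We multiply \eqref{relen} on $[s,t_1]$ by $2\lambda e^{2\lambda s}$, integrate in $s$, and add \eqref{relen} on $[0,t_1]$. With \eqref{F} and \eqref{rhonorm}, this gives
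\begin{equation}\label{step1}
\Gamma(t_1)\leq C\bigl(\sqrt{E_0}+\mu e^{\lambda t_1}+\Lambda\bigr).
\end{equation}

We estimate $\Lambda$ by duality. Let $\ph$ be given by Lemma \ref{lin} (2) with $g=e^{\lambda t}w$, and let $j(t)=\norm{\pa_t\ph}+\norm{\mathbf A\ph}$. Then $\norm{\na\ph}\leq Cj$ and
\begin{equation}\label{dualb}
\sup_{[0,t_1]}e^{-\lambda t}\norm{\na\ph}+\norm{e^{-\lambda t}j}_{L^2(0,t_1)}\leq C\Lambda .
\end{equation}
For a test field $\psi$ we set
\[
\mathcal L(\psi)=\int_0^{t_1}\!\!\int\bigl(-w\cdot(\pa_t\psi+\ub\cdot\na\psi)+(w\cdot\na\ub)\cdot\psi+\na w:\na\psi\bigr),
\]
so that $\mathcal L(\ph)=\Lambda^2$. Let $\zeta=\RR\ph$, with center $h(t)$, and $\tilde\ph=\ph-\zeta$. In the ball, $\tilde\ph$ equals $\overline\ph(t)$. We have
\[
\pa_t\zeta=\RR(\pa_t\ph+h'\cdot\na\ph)-h'\cdot\na\zeta,
\]
and $\overline\ph\,'$ is the mean value of $\pa_t\ph+h'\cdot\na\ph$ on $B_{2\ep}$. So $\tilde\ph$ is a test field, and by \eqref{restr}, \eqref{restr2} and \eqref{vel},
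\begin{equation}\label{zeta}
\norm{\na\zeta}\leq C\ep^{2/3}j,\qquad\norm{\pa_t\zeta}+\ep^{d/2}|\overline\ph\,'|\leq C\bigl(j+\beta\norm{\na w}\norm{\na\ph}\bigr).
\end{equation}
Using $\tilde\ph$ in \eqref{weakw}, we find
\begin{multline*}
\Lambda^2=\mathcal L(\zeta)+\int\rho w\cdot\tilde\ph\Big|_{t=0}\\
+\int_0^{t_1}\Bigl(\int w\cdot(v\cdot\na\tilde\ph)+(\rho_\ep-1)|B|\,\ell\cdot\overline\ph\,'-\langle F,\tilde\ph\rangle\Bigr)dt .
\end{multline*}
The term at $t=0$ is at most $C\sqrt{E_0}\,\Lambda$, by \eqref{rhonorm} and \eqref{dualb}. The field $\zeta$ vanishes outside $B_{2\ep}$, and $\norm w_{L^2(B_{2\ep})}\leq C\ep^{2/3}\norm{\na w}$. So the space integral in $\mathcal L(\zeta)$ is at most
\[
C\ep^{2/3}\norm{\na w}\bigl(j+\beta\norm{\na w}\norm{\na\ph}\bigr).
\]
By \eqref{vel} and \eqref{zeta}, the term containing $\ell$ obeys the same bound with $\ep^{2/3}$ replaced by $\ep^{(d-1)/2}\beta$. Both of these factors are at most $\ep^{1/4}$, and their products with $\beta$ are at most 1. Finally,
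\[
\Bigl|\int w\cdot(v\cdot\na\tilde\ph)\Bigr|\leq C\norm{\na w}\bigl(\norm{\na w}+\ep^{d/2}\bigr)\norm{\na\ph}.
\]
Collecting these bounds and \eqref{F}, we get
\[
\Lambda^2\leq C\sqrt{E_0}\,\Lambda+C\int_0^{t_1}\Bigl(\bigl(\ep^{1/4}\norm{\na w}+\mu\bigr)j+\norm{\na w}^2\norm{\na\ph}\Bigr)dt .
\]
We apply \eqref{dualb}, divide by $\Lambda$, and insert the result in \eqref{step1}. The term $C\ep^{1/4}\Gamma(t_1)$ is absorbed, and we are left with
\begin{equation}\label{boot}
\Gamma(t_1)\leq C_1\Bigl(\sqrt{E_0}+\mu e^{\lambda t_1}+\int_0^{t_1}e^{\lambda t}\norm{\na w}^2dt\Bigr).
\end{equation}

Suppose that $\Gamma(t)\leq2C_1(\sqrt{E_0}+\mu e^{\lambda t})$ on $[0,t_1]$. The last integral is then
\[
e^{-\lambda t_1}\Gamma(t_1)^2+\lambda\int_0^{t_1}e^{-\lambda t}\Gamma(t)^2dt\leq C\bigl(E_0+\mu^2e^{\lambda t_1}\bigr).
\]
If $E_0$ and $\mu$ are small, \eqref{boot} improves the constant $2C_1$ to $\frac32C_1$. Since $\Gamma$ is continuous and $\Gamma(0)=0$, the bound holds on all of $[0,t_0]$.
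\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Analyticity was proved in Lemma \ref{analytic}. We split $[s,t]$ into intervals of length at most 1 and we use Lemma \ref{decay} on each of them. This gives
\[
\int_s^t\norm{\na w}\leq C\sqrt{E_0}\,e^{-\lambda s}+C\mu(1+t-s).
\]
By Proposition \ref{prop} (3) and \eqref{vel},
\[
|h_\perp'-\ep^dM(h_\perp)|\leq C\ep^{d+1/2}+C\beta\norm{\na w}.
\]
Now $\beta\mu=\ep^{d+1/2}$, and $\beta\sqrt{E_0}\leq C(\beta\sqrt{\EE_0}+\ep)$ by \eqref{E0}. This proves \eqref{main}.

For \eqref{ode}, let $K$ be a compact neighborhood of $Y([0,\tau_1])$. The function $M$ is Lipschitz on $K$. By \eqref{main} and Gronwall's lemma, \eqref{ode} holds as long as $h_\perp$ stays in $K$. When its right-hand side is small, it prevents $h_\perp$ from reaching $\pa K$.
\end{proof}

\section{The drift in a plane channel}\label{drift}

From now on $\omega=(-1,1)$, so $U$ is a polynomial of degree at most two. Let $h=(0,y_0)$. By reflection we may assume that $y_0\leq0$, and we let $b=1+y_0$ be the distance to the wall. In this section $z=y-y_0$, the norm is that of $L^2(-1,1)$, and the constants do not depend on $y_0$.

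Let $k\in\R^{d-1}$ be the Fourier variable of $x_\parallel$. We set
\begin{gather*}
\ka=|k|,\qquad\kk=1+\ka,\qquad\theta=\min(1,b^2\kk^2),\\
L=\pa_y^2-\ka^2,\qquad\DD=(U-U(y_0))L-U''.
\end{gather*}
Let $P$ and $Q$ be the solutions of
\[
L^2P=\delta_{y_0},\qquad L^2Q=(\pa_y^2+\ka^2)\delta_{y_0}
\]
which vanish at $y=\pm1$ together with their first derivatives. The Green function $P$ is symmetric in $(y,y_0)$, and $Q=(\pa_{y_0}^2+\ka^2)P$. The distribution $LQ$ is the sum of $\delta_{y_0}$ and a bounded function, so $zLQ$ and $\DD Q$ are functions. We define
\[
I_1=\int_{-1}^1P\,zLQ\,dy,\qquad I_2=\int_{-1}^1P\,(z^2LQ-2Q)\,dy .
\]

\begin{lem}\label{PQ}
We have
\begin{equation}\label{PQb}
\norm P+\kk\norm{zP}\leq C\theta\kk^{-7/2},\qquad\norm{zLQ}+\kk\norm Q\leq C\kk^{-1/2}.
\end{equation}
In particular $|I_2|\leq C\theta\kk^{-5}$. Moreover
\begin{equation}\label{I1}
\bigl|I_1+\ka^{-4}f(\ka b)\bigr|\leq Cb^2\ka^{-2}e^{-\ka/4},\qquad f(t)=\tfrac14t^2\bigl(1-\tfrac23t+t^2\bigr)e^{-2t}.
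\end{equation}
\end{lem}
\begin{proof}
For $\ka\leq1$, the function $P$ is $C^2$ in $(y,y_0)$ and smooth on each side of the diagonal, uniformly in $\ka$. It vanishes to second order at $y_0=-1$. Hence $|P|\leq Cb^2$, the functions $Q$ and $zLQ$ are bounded, and all the claims follow.

For $\ka\geq1$ we compare with the half-line $y>-1$. There the solutions are $P^+=\ka^{-3}p^+$ and $Q^+=\ka^{-1}q^+$, where, with $s=\ka(1+y)$ and $t=\ka b$,
\begin{align*}
4p^+&=(1+|s-t|)e^{-|s-t|}-(1+s+t+2st)e^{-s-t},\\
2q^+&=|s-t|e^{-|s-t|}-(t-s+2st)e^{-s-t},\\
(\pa_s^2-1)q^+&=-e^{-|s-t|}+(2t-1)e^{-s-t}\qquad(s\neq t).
\end{align*}
These three functions, and the $s$-derivatives of the first two, are bounded by $Ce^{-|s-t|/2}$. For $p^+$ and $\pa_sp^+$ there is an additional factor $\min(1,t^2)$, because they vanish to second order at $t=0$. Thus $P^+$ and $Q^+$ satisfy \eqref{PQb}.

The differences $P-P^+$ and $Q-Q^+$ solve $L^2g=0$. Their boundary data vanish at $y=-1$. At $y=1$ they are $O(b^2e^{-\ka/2})$ and $O(e^{-\ka/2})$ respectively. The energy estimate for $L^2$ bounds their $H^2$ norms by $Cb^2e^{-\ka/3}$ and $Ce^{-\ka/3}$. This proves \eqref{PQb}, and it shows that, up to the error in \eqref{I1},
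\[
I_1=\ka^{-4}\int_0^\infty p^+\,(s-t)\,(\pa_s^2-1)q^+\,ds .
\]
We expand this product into the terms containing $e^{-2|s-t|}$, $e^{-|s-t|-s-t}$ and $e^{-2s-2t}$. Their integrals are $\frac14e^{-2t}$ times, respectively,
\[
-\tfrac12(1+t)^2,\qquad2t+\tfrac12t^2-\tfrac43t^3-t^4,\qquad(1-2t)\bigl(\tfrac12-t^2\bigr).
\]
The sum of the three integrals is $-f(t)$.
\end{proof}

\begin{lem}\label{formula}
Let $\gamma_2=2$ and $\gamma_3=\frac56$. Then
\begin{equation}\label{Mform}
M(y_0)=-\gamma_d\,U'(y_0)\int_0^\infty\ka^d\Bigl(U'(y_0)I_1+\frac{U''}2I_2+I_3\Bigr)d\ka,
\end{equation}
where $|I_3|\leq C\theta\kk^{-6}$. If $U=R(1-y^2)$ with $R$ small, then $|I_3|\leq CR^2\kk^{-6}$ with $C$ independent of $R$.
\end{lem}
\begin{proof}
Consider the operator of \eqref{outer} with a general force $F$. Eliminating the pressure, we find the Orr--Sommerfeld equation
\begin{equation}\label{OS}
\Delta^2Z_\perp-\bigl((U-U(y_0))\Delta-U''\bigr)\pa_1Z_\perp=\pa_y\dive F-\Delta F_\perp,
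\end{equation}
with $Z_\perp=\pa_yZ_\perp=0$ on the walls. We claim that, for almost every $k$ and every $\phi\in L^2(-1,1)$, the equation $(L^2-ik_1\DD)g=\phi$ has a unique solution $g\in H^2_0$, and that
\begin{equation}\label{OSb}
\kk^2\norm g\leq C\norm{Lg}\leq C\kk^{-2}\norm\phi .
\end{equation}
The first inequality holds for all $g\in H^2_0$. For the second, note that $\BB_h$ commutes with translations in $x_\parallel$. So the bound of Lemma \ref{lin} (1) holds for almost every Fourier mode, for the norm $\norm\psi_k^2=\norm{\pa_y\psi}^2+\ka^2\norm\psi^2$. A divergence free mode satisfies $\norm{L\psi_\perp}\leq2\ka\norm\psi_k$. The lateral force $\ka^{-2}\phi$ therefore has dual norm at most $C\ka^{-1}\kk^{-2}\norm\phi$. By \eqref{OS}, the lateral component of the corresponding solution is a function $g$ as claimed. Uniqueness follows from the Fredholm alternative.

For the force in \eqref{outer}, the Fourier transform of the right-hand side of \eqref{OS} is
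\[
ick_1(\pa_y^2+\ka^2)\delta_{y_0},\qquad c=\tfrac12(d+2)\varpi_d\,U'(y_0).
\]
Let $Z^S$ be the solution of \eqref{outer} with $\CC_h$ replaced by zero. Then $\widehat{Z^S_\perp}=ick_1Q$. The difference $Z-Z^S$ belongs to $V$, and the transform of its lateral component is $ick_1g$, where
\[
(L^2-ik_1\DD)g=ik_1\DD Q,\qquad g\in H^2_0.
\]
By \eqref{PQb} and \eqref{OSb} we have $\norm{Lg}\leq C\kk^{-3/2}$, and so
\begin{equation}\label{I3}
\Bigl|\int_{-1}^1P\,\DD g\Bigr|\leq C\bigl(\norm{zP}\norm{Lg}+\norm P\norm g\bigr)\leq C\theta\kk^{-6}.
\end{equation}
Testing the equation for $g$ with $P$ gives
\[
ick_1g(y_0)=-ck_1^2\Bigl(U'(y_0)I_1+\frac{U''}2I_2+\int_{-1}^1P\,\DD g\Bigr).
\]
By Lemma \ref{PQ} and \eqref{I3}, this is integrable in $k$.

The function $Z_\perp^S$ is odd in $x_1$, so its means on spheres centered at $h$ vanish. Hence $M(y_0)$ is the value at $h$ of the even part of $(Z-Z^S)_\perp$, which is continuous near $h$ by Lemma \ref{reg}. Taking the trace on $y=y_0$ and inverting the Fourier transform, we obtain
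\[
M(y_0)=(2\pi)^{1-d}\int_{\R^{d-1}}\operatorname{Re}\bigl(ick_1g(y_0)\bigr)dk .
\]
In polar coordinates this is \eqref{Mform}, where $I_3$ is the average of $\operatorname{Re}\int P\,\DD g$ over the directions of $k$, with weight $k_1^2$.

For the Poiseuille flow with small $R$, the form $\BB_h$ is uniformly coercive by \eqref{garding}. The constant in \eqref{OSb} is then independent of $R$, and each of the two occurrences of $\DD$ brings a factor $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{focus} (1)]
The integral $\int_0^\infty\ka^d\theta\kk^{-5}d\ka$ is $O(b^2|\ln b|)$ if $d=2$ and $O(b)$ if $d=3$. Lemmas \ref{PQ} and \ref{formula} therefore give
\[
M(-1+b)=b^{3-d}\Bigl(\gamma_d\,U'(-1)^2\int_0^\infty t^{d-4}f(t)\,dt+o(1)\Bigr).
\]
The last integral equals $\frac7{48}$ if $d=2$ and $\frac{11}{96}$ if $d=3$. This is \eqref{wall} at the lower wall, and the upper wall follows by reflection. So $M$ is positive near $-1$ and negative near $1$. Being analytic, it has a finite non-zero number of zeros.
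\end{proof}

The behavior at the center is decided by the function $I_0=-I_2|_{y_0=0}$. It is negative for small $\ka$ and positive for large $\ka$, so we have to compute it.

\begin{lem}\label{center}
For $d=2$ and $d=3$ we have $J_d:=\int_0^\infty\ka^dI_0\,d\ka>0$.
\end{lem}
\begin{proof}
In this proof we write $\mathsf s=\sinh\ka$, $\mathsf c=\cosh\ka$ and $\mathsf d=\ka+\mathsf{sc}$. For $y_0=0$ the functions $P$ and $Q$ are even. With $t=\ka y\in[0,\ka]$ we have $P=\ka^{-3}p$ and $Q=\ka^{-1}q$, where
\begin{align*}
4p&=t\cosh t-\sinh t+\frac{\mathsf s^2-\ka^2}{\mathsf d}\cosh t-\frac{\mathsf s^2}{\mathsf d}\,t\sinh t,\\
2q&=t\cosh t-\frac{\ka^2}{\mathsf d}\cosh t-\frac{\mathsf c^2}{\mathsf d}\,t\sinh t .
\end{align*}
Indeed, the terms without $\mathsf d$ produce the right singularities at $t=0$, and the others give the boundary conditions at $t=\ka$. Let
\begin{gather*}
p_1=t\cosh t-\sinh t,\qquad p_2=\cosh t,\qquad p_3=t\sinh t,\\
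n_1=t\cosh t-t^2\sinh t,\qquad n_2=t^2\cosh t-t\sinh t,\qquad n_3=\cosh t .
\end{gather*}
Since $q''-q=\sinh t-\mathsf c^2\mathsf d^{-1}\cosh t$, we find
\[
2\ka^5\mathsf d^2I_0=\int_0^\ka\bigl(\mathsf d\,p_1+(\mathsf s^2-\ka^2)p_2-\mathsf s^2p_3\bigr)\bigl(\mathsf d\,n_1+\mathsf c^2n_2-\ka^2n_3\bigr)dt .
\]
The integrals $m_{ij}=\int_0^\ka p_in_j\,dt$ are elementary:
\begin{align*}
m_{11}&=\bigl(\tfrac74\ka^2+\tfrac98\bigr)\mathsf{sc}-\bigl(\tfrac12\ka^3+\tfrac94\ka\bigr)\bigl(\mathsf s^2+\tfrac12\bigr),\\
m_{12}&=\bigl(\tfrac12\ka^3+\tfrac94\ka\bigr)\mathsf{sc}-\bigl(\tfrac74\ka^2+\tfrac98\bigr)\mathsf s^2+\tfrac18\ka^4-\tfrac98\ka^2,\\
m_{13}&=\tfrac12\ka\,\mathsf{sc}-\tfrac34\mathsf s^2+\tfrac14\ka^2,\qquad m_{21}=\ka\,\mathsf{sc}-\tfrac12(\ka^2+1)\mathsf s^2,\\
m_{22}&=\tfrac12(\ka^2+1)\mathsf{sc}-\ka\,\mathsf s^2+\tfrac16\ka^3-\tfrac12\ka,\qquad m_{23}=\tfrac12\mathsf d,\\
m_{31}&=-\bigl(\tfrac12\ka^3+\tfrac54\ka\bigr)\mathsf{sc}+\bigl(\tfrac54\ka^2+\tfrac58\bigr)\mathsf s^2+\tfrac18\ka^4+\tfrac58\ka^2,\\
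m_{32}&=m_{22}-m_{11},\qquad m_{33}=\tfrac12\ka\,\mathsf s^2-\tfrac14\mathsf{sc}+\tfrac14\ka .
\end{align*}
Summing them and using $\mathsf c^2=1+\mathsf s^2$, we obtain $I_0=N/(48\ka^5\mathsf d^2)$ with
\begin{equation}\label{N}
N=27\,\mathsf s^2\mathsf d-(4\ka^5+30\ka^3)\mathsf s^2+(3\ka^4-12\ka^2)\mathsf{sc}-\ka^5-42\ka^3 .
\end{equation}

We first bound the negative part. The function $N$ is odd and entire. We expand it using $8\mathsf s^3\mathsf c=\sinh4\ka-2\sinh2\ka$. The coefficients of $\ka$, $\ka^3$ and $\ka^5$ vanish. For odd $j\geq7$, the coefficient of $\ka^j$ is $2^jN_j/j!$, where
\[
N_j=\tfrac{27}8\,2^j+\tfrac{27}4(j-1)+\tfrac3{32}(j)_4-\tfrac32(j)_2-\tfrac{15}8(j)_3-\tfrac1{16}(j)_5
\]
and $(j)_i=j(j-1)\cdots(j-i+1)$. The coefficients of $\ka^7$, $\ka^9$ and $\ka^{11}$ are $-\frac85$, $\frac2{21}$ and $\frac{542}{4725}>\frac1{10}$. All the following ones are positive. Indeed, for $j=11$ the first term of $N_j$ is $6912$ and the three negative terms add up to $-5486.25$. When $j\geq11$ increases by 2, the first term is multiplied by 4 and each negative term by at most $156/56$. Consequently
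\[
N\geq-\tfrac85\ka^7\bigl(1-\tfrac1{16}\ka^4\bigr),
\]
and $I_0\geq0$ for $\ka\geq2$. Moreover $\mathsf d\geq2\ka+\frac23\ka^3\geq4\ka^2/\sqrt3$. Hence
\begin{equation}\label{neg}
\int_0^2\ka^2\max(-I_0,0)\,d\ka\leq\frac1{160}\int_0^2\Bigl(1-\frac{\ka^4}{16}\Bigr)d\ka=\frac1{100}.
\end{equation}

Now let $\ka\geq4$. The third term of \eqref{N} is positive, $1\leq\mathsf d/\mathsf s^2\leq1.01$, and the functions $\ka^i/\mathsf s^2$ are decreasing for $i\leq5$. Since $\sinh^24>744$,
\[
\frac N{\mathsf d^2}\geq\frac{27}{1.01}-\frac{6016}{744}-\frac{3712}{744^2}>18 .
\]
So $\int_4^\infty\ka^2I_0\,d\ka\geq\frac38\int_4^\infty\ka^{-3}d\ka=\frac3{256}$. With \eqref{neg}, we conclude that
\[
J_2\geq\frac3{256}-\frac1{100}>0,\qquad J_3\geq4\cdot\frac3{256}-2\cdot\frac1{100}>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinch} (1)]
For small $R$, \eqref{S} follows from \eqref{garding} and the Poincar\'e inequality. The reflection $y\mapsto-y$ shows that $M$ is odd. We divide \eqref{Mform} by $y_0$ and let $y_0\to0$. By Lemma \ref{PQ}, the integral of $\ka^d|I_1|$ stays bounded, and we can pass to the limit in the integral of $\ka^dI_2$ by dominated convergence. Since $U'(y_0)=-2Ry_0$ and $U''=-2R$, we get
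\[
M'(0)=2\gamma_dR^2\bigl(J_d+O(R)\bigr).
\]
By Lemma \ref{center} this is positive for small $R$. As $M$ is negative near $y=1$, it vanishes in $(0,1)$.
\end{proof}

\section{Passing to large times}\label{limit}

It remains to deduce the second parts of Theorems \ref{focus} and \ref{pinch} from \eqref{main}. Both statements become stronger when $\eta$ decreases. We may therefore assume that the points of $\mathcal Z\cup\{-1,1\}$ are at mutual distances larger than $4\eta$. Let $K=[-1+\frac\eta2,1-\frac\eta2]$ and $Y_\ep(\tau)=h_\perp(\ep^{-d}\tau)$. By Theorem \ref{law} and \eqref{data}, as long as $Y_\ep$ stays in $K$,
\begin{equation}\label{pseudo}
\Bigl|Y_\ep(\tau_2)-Y_\ep(\tau_1)-\int_{\tau_1}^{\tau_2}M(Y_\ep)\Bigr|\leq C\sqrt{\ep_1}\,(1+\tau_2-\tau_1).
\end{equation}

Let $J$ be a connected component of $\{y\in K;\ \dist(y,\mathcal Z)\geq\eta/2\}$. There are finitely many of them, and there is $c>0$ such that $|M|\geq c$ on all of them. Suppose for instance that $M\geq c$ on $J$; the other case is symmetric. If $\ep_1$ is small and $Y_\ep$ stays in $J$ during $[\tau_1,\tau_2]$, then \eqref{pseudo} gives
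\[
Y_\ep(\tau_2)-Y_\ep(\tau_1)\geq\frac c2(\tau_2-\tau_1)-\frac\eta4 .
\]
This has two consequences:
\begin{enumerate}
\item[(a)] $Y_\ep$ cannot cross a subinterval of $J$ of length $\eta/2$ in the direction opposite to $M$;
\item[(b)] $Y_\ep$ cannot stay in $J$ during a time interval longer than $6/c$.
\end{enumerate}

By \eqref{wall}, $M$ points inwards on the two extreme components. So (a) shows that $Y_\ep$ never reaches $\pa K$, and \eqref{pseudo} holds on the whole interval of existence.

Let $J'=\{y\in J;\ \dist(y,\mathcal Z)\geq\eta\}$. Suppose that $Y_\ep$ is in $J'$ at some time. It cannot leave $J$ in the direction opposite to $M$, by (a) and the previous paragraph. By (b) it leaves $J$ through the other end within time $6/c$, unless the interval of existence ends before. After that, (a) prevents it from coming back to $J'$. Thus all visits to $J'$ take place in a time interval of length $6/c$. This gives the bound on the measure in Theorem \ref{focus}. If $T=\infty$, it also shows that $\dist(Y_\ep,\mathcal Z)<\eta$ for all large times. By continuity, $Y_\ep$ then stays within $\eta$ of a single zero. Theorem \ref{focus} is proved.

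In the setting of Theorem \ref{pinch}, we have $M>0$ on $(0,y_-)$ and $M<0$ on $(y_+,1)$. By symmetry we may assume that $Y_\ep(0)\geq\eta$. We apply (a) and (b) to $J=[\frac\eta2,y_--\frac\eta2]$. By (a), $Y_\ep$ stays above $\eta/2$. By (b), it is at least $y_--\frac\eta2$ at some time $\tau\leq6/c$, and by (a) it stays above $y_--\eta$ afterwards. The same argument on $[y_++\frac\eta2,1-\frac\eta2]$ shows that $Y_\ep\leq y_++\eta$ for $\tau\geq6/c$. This finishes the proof of Theorem \ref{pinch}.

\end{document}
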